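\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,dsfont,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{How steep can the reliability polynomial of a network be?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boolean functions, reliability polynomials, percolation, noise sensitivity}
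\subjclass[2020]{60K35, 68Q06}

\begin{document}

\begin{abstract}
In~\cite{ms}, Moore and Shannon proved that the probability that two terminals are connected in a network with \(n\) unreliable edges has slope \(O(n^{1/2})\). The Majority function shows that this cannot be improved for general increasing functions, which leaves the question of whether networks can come close to it. We show that they cannot: the slope is \(O(n^{1/2-c})\) for a universal constant \(c>0\), whatever the graph. It follows that a sequence of connection events, in arbitrary graphs, is noise sensitive exactly when its largest influence tends to zero. It also follows that the exponent \(1/2\) in the two-ghost inequality can be increased on every amenable transitive graph.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the square-root bound of Moore and Shannon~\cite{ms} on the slope of a reliability polynomial can be improved by a power of the number of edges, uniformly over all networks. One step of the proof resembles an argument which Forsstr\"om~\cite{f} used to study increasing Boolean functions under resampling.

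We begin with the definitions needed to state the problem. Let \(G=(V,E)\) be a finite undirected graph. Parallel edges are allowed, while loops play no role and are always discarded. For \(p\in(0,1)\), let \(\PP_p\) be the law of the random set \(\omega\subseteq E\) which contains each edge independently with probability \(p\). The edges in \(\omega\) are \emph{open}, the others are \emph{closed}, and the vertex sets of the components of \((V,\omega)\) are the \emph{clusters} of \(\omega\).

\begin{definition}
A \emph{network} is a pair \((G,K)\), where \(K\subseteq V\) is a set of \emph{terminals}.
\begin{enumerate}[(i)]
\item An edge \(e\) is \emph{pivotal} if its endpoints lie in two different clusters of \(\omega\setminus\{e\}\), both of which contain a terminal. The \emph{influence} of \(e\) is \(I_e(p)\coloneqq\PP_p(e\text{ is pivotal})\).
\item If \(K=\{s,t\}\), the \emph{connection function} is \(f(\omega)\coloneqq\mathds{1}(s\text{ and }t\text{ lie in the same cluster})\), and the \emph{reliability polynomial} is \(\rho(p)\coloneqq\EE_p[f]\).
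\end{enumerate}
\end{definition}

For two terminals, the Margulis--Russo formula gives \(\rho'(p)=\sum_e I_e(p)\). In~\cite{ms} it was shown that
\begin{equation}\label{eq: ms}
\rho'(p)\leq\sqrt{\frac{|E|\,\rho(p)(1-\rho(p))}{p(1-p)}}.
\end{equation}
Say that a network \emph{amplifies the gap \(1/m\)} at \(p\) if \(\rho(p)\leq1/4\) and \(\rho(p+1/m)\geq3/4\). By~\eqref{eq: ms}, such a network has at least of order \(m^2\) edges. The inequality holds for every increasing Boolean function, and for the Majority function it is sharp up to a constant. For series-parallel networks the correct order is \(m^\alpha\), with \(\alpha=\log2/\log(\sqrt5-1)\approx3.27\), by a construction of Valiant~\cite{v} and a lower bound of Boppana~\cite{b}. Dubiner and Zwick~\cite{dz} showed that general networks can do better, and related the problem to critical exponents in percolation. As far as we know, the exponent \(2\) in the lower bound for general networks has not been improved since~\cite{ms}.

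The same square root appears in percolation theory. It is behind the correlation length inequality \(\nu\geq2/d\) of Chayes, Chayes, Fisher and Spencer~\cite{ccfs}, the two-arm bound of Aizenman, Kesten and Newman~\cite{akn}, and Hutchcroft's two-ghost inequality~\cite{h1}. The known improvements of these bounds use extra information, such as the geometry of \(\mathbb{Z}^d\)~\cite{c} or a power-law bound on the size of critical clusters~\cite{dm,h2}. This leads to the following question, which is implicit in~\cite{ms,b,dz}.

\begin{question}\label{question}
Fix \(p\in(0,1)\). Are there two-terminal networks with \(n\to\infty\) edges for which \(\rho'(p)\geq n^{1/2-o(1)}\)? In particular, can the gap \(1/m\) be amplified with \(m^{2+o(1)}\) edges?
\end{question}

Our main result answers both parts in the negative. It holds for any number of terminals and for any subset of the edges.

\begin{theorem}\label{theorem: main}
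There are universal constants \(c\in(0,1/4]\) and \(C<\infty\) such that for every network \((G,K)\), every \(F\subseteq E\) and every \(p\in(0,1)\),
\begin{equation*}
\sum_{e\in F}I_e(p)\leq\frac{C}{p(1-p)}\,|F|^{1/2-c}\,|K|^{1/2+c}.
\end{equation*}
\end{theorem}

\begin{remark}
With two terminals and \(F=E\), the theorem gives \(\rho'(p)\leq2C|E|^{1/2-c}/(p(1-p))\). Hence amplifying the gap \(1/m\) at a fixed \(p\) requires at least of order \(m^{2+4c}\) edges.
\end{remark}

The first consequence concerns dynamics. Let \((\omega_t)_{t\geq0}\) be the stationary process in which each edge is resampled at rate one. A sequence \((f_n)\) of Boolean functions, with parameters \((p_n)\), is \emph{noise sensitive}~\cite{bks} if \(\Cov(f_n(\omega_0),f_n(\omega_t))\to0\) for each \(t>0\). It is \emph{volatile}~\cite{js} if the number of times that \(f_n(\omega_t)\) changes value during \([0,1]\) tends to infinity in probability. It is \emph{non-degenerate} if \(\EE_{p_n}[f_n]\) stays bounded away from zero and one.

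\begin{corollary}\label{corollary: noise}
Let \((f_n)\) be the connection functions of any sequence of two-terminal networks, and let \((p_n)\) be bounded away from zero and one. Then \((f_n)\) is noise sensitive if and only if \(\max_eI_e(p_n)\to0\). If this holds and \((f_n)\) is non-degenerate, then \((f_n)\) is volatile.
\end{corollary}

\begin{remark}
For general increasing functions this is false: Majority has vanishing influences, but is neither noise sensitive nor volatile. Noise sensitivity of connection events was first proved for planar crossings in~\cite{bks}, and has since been studied for other particular graphs, for instance hierarchical lattices~\cite{abmt}. For critical crossings in \(\mathbb{Z}^d\) it can be deduced from~\cite{ss} and the recent result that there is no infinite cluster at criticality~\cite{oai}. Corollary~\ref{corollary: noise} needs no information about the graphs or about the sizes of their clusters.
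\end{remark}

The second consequence concerns infinite graphs. Recall that the \emph{free energy} of a transitive graph is \(\kappa(p)\coloneqq\EE_p[1/|\cC_o|]\), where \(\cC_o\) is the cluster of a fixed vertex \(o\).

\begin{corollary}\label{corollary: amenable}
Let \(G\) be an infinite, connected, amenable, vertex-transitive graph of finite degree \(\Delta\), and let \(c,C\) be as in Theorem~\ref{theorem: main}.
\begin{enumerate}[(i)]
\item For every edge \(e\), every \(p\in(0,1)\) and every integer \(r\geq1\), the probability that the endpoints of \(e\) lie in different clusters of \(\omega\setminus\{e\}\), each with at least \(r\) vertices, is at most
\[
\frac{8C\sqrt{\Delta}}{p(1-p)}\,r^{-1/2-c}.
\]
\item The function \(\kappa\) is twice differentiable on \((0,1)\), and \(\kappa''\) is locally H\"older continuous with exponent \(c\).
\end{enumerate}
\end{corollary}

\begin{remark}
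The two-ghost inequality~\cite{h1} gives the bound \(O(r^{-1/2})\) in (i). It also applies to nonamenable unimodular graphs, provided that one of the clusters is required to be finite; we do not treat that case. It is conjectured that \(\kappa\) is twice but not three times differentiable at the critical point (see~\cite[Conjecture~1.13]{h3}). The first half of this was proved for the square lattice in~\cite{k}, under a moment assumption in~\cite{akn}, and in a nonamenable setting in~\cite{h3}. Part (ii) gives it for all amenable transitive graphs, of any growth. We prove nothing about the third derivative.
\end{remark}

\begin{remark}
In~\cite{f}, monotonicity is used to write the number of pivotal bits as a linear expression in the function, and the Cauchy--Schwarz inequality then controls its behaviour under resampling. This gives information about functions whose total influence has the maximal order \(\sqrt n\). We apply two similar steps to the event that a set of vertices reaches a large cluster (Lemma~\ref{lemma: linear}). In doing so we restrict the linear expression to the edges seen by an exploration, as in~\cite{os}; a similar estimate goes back to Newman~\cite{n}.

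The outcome is that a pivotal edge usually still has clusters of volume \(r\) on both sides after a fraction \(\eps\approx(r\log r)^{-1/2}\) of the edges is removed. On the other hand, every graph has a scale \(r\) of bounded size at which only a fraction \(\delta\eps\) of the edges are of this kind, with \(\delta\) small. Keeping a fraction \(\eps\) of the edges random therefore leaves a network with about \(\delta\eps^2n\) relevant edges, and iterating this gives the power saving. The iteration is a shrinkage argument, of the kind used for read-once formulas in~\cite{hry}.
\end{remark}

Section~\ref{sec: background} collects notation and two estimates for explorations. In Section~\ref{sec: fragile} we show that large clusters are rarely destroyed by removing a few edges, and in Section~\ref{sec: gap} we find the scale \(r\). Section~\ref{sec: main} contains the proofs of Theorem~\ref{theorem: main} and its corollaries.

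\section{Background and notation}\label{sec: background}

In this section we fix notation, prove two lemmas about explorations, and quote the results on noise sensitivity that we need. We write \(a\lesssim b\) if \(a\) is at most a universal constant times \(b\).

Let \(\omega_e\coloneqq\mathds{1}(e\in\omega)\), and let \(\cC_x=\cC_x(\omega)\) be the cluster of the vertex \(x\). The \emph{volume} of \(U\subseteq V\) is \(\vol(U)\coloneqq\sum_{v\in U}\deg(v)\). An edge \emph{touches} \(U\) if it has an endpoint in \(U\), so at most \(\vol(U)\) edges touch \(U\).

The \emph{\(\eps\)-thinning} \(\omega^\eps\) is obtained from \(\omega\) by removing each edge independently with probability \(\eps\). If \(\omega\) has law \(\PP_p\), then \(\omega^\eps\) has law \(\PP_{p(1-\eps)}\). Following~\cite{ab}, a \emph{ghost field of intensity \(h>0\)} colours each vertex \(v\) green with probability \(1-e^{-h\deg(v)}\), independently of everything else. A set \(U\) then contains no green vertex with probability \(e^{-h\vol(U)}\).

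An \emph{exploration} reveals edges one at a time, each chosen as a function of what has been seen so far. Suppose that an event \(A\) is decided by an exploration which reveals at most \(T\geq1\) edges. After padding with extra independent bits, the revealed states \(\xi_1,\dots,\xi_T\) are i.i.d.\ with mean \(p\), and \(A\) is identified with a subset of \(\{0,1\}^T\) which does not depend on \(p\). We set \(Z_t\coloneqq\sum_{i\leq t}(\xi_i-p)\) and \(Z^*\coloneqq\max_{t\leq T}|Z_t|\).

\begin{lemma}\label{lemma: exploration}
Let \(A\) be as above, let \(u\geq2\) and let \(\ell\in\{1,2\}\). There is a constant \(C_u\), depending only on \(u\), such that the following hold.
\begin{enumerate}[(i)]
\item \(\EE_p[(Z^*)^\ell\mathds{1}_A]\leq C_uT^{\ell/2}\,\PP_p(A)^{1-1/u}\).
\item \(\bigl|\frac{d^\ell}{dp^\ell}\PP_p(A)\bigr|\leq C_u(p(1-p))^{-\ell}\,T^{\ell/2}\,\PP_p(A)^{1-1/u}\).
\item \(\PP_{(1-\eps)/2}(A)\leq e^{3\eps^2T}\,\PP_{1/2}(A)^{5/6}\) for all \(\eps\in(0,1)\).
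\end{enumerate}
\end{lemma}

\begin{proof}
By the inequalities of Doob and Hoeffding, all moments of \(Z^*/\sqrt T\) are bounded uniformly in \(p\) and \(T\). Thus (i) follows from H\"older's inequality.

Differentiating \(\sum_{\xi\in A}p^{|\xi|}(1-p)^{T-|\xi|}\), where \(|\xi|=\sum_i\xi_i\), shows that the first two derivatives of \(\PP_p(A)\) are
\[
\frac{\EE_p[Z_T\mathds{1}_A]}{p(1-p)}\qquad\text{and}\qquad\frac{\EE_p\bigl[(Z_T^2-p(1-p)T-(1-2p)Z_T)\mathds{1}_A\bigr]}{(p(1-p))^2}.
\]
Hence (ii) follows from (i).

For (iii), the density of \(\PP_{(1-\eps)/2}\) with respect to \(\PP_{1/2}\) on \(\{0,1\}^T\) has sixth moment
\[
\Bigl(\frac{(1-\eps)^6+(1+\eps)^6}{2}\Bigr)^T\leq(\cosh6\eps)^T\leq e^{18\eps^2T},
\]
and we apply H\"older's inequality once more.
\end{proof}

The next lemma is the linearisation and Cauchy--Schwarz step described in the introduction. The point is that the bound is proportional to the probability of the event, and is uniform in \(H\) and \(S\).

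\begin{lemma}\label{lemma: linear}
Consider a ghost field of intensity \(h\) on \(G\). Let \(H\) be a subgraph of \(G\) and let \(S\) be a set of vertices of \(H\). Let \(M(q)\) be the probability under \(\PP_q\) that some vertex of \(S\) is joined to a green vertex by an open path in \(H\), possibly of length zero. Then for \(1/8\leq q'\leq q\leq1/2\),
\[
M(q)-M(q')\leq\frac{4(q-q')}{\sqrt h}\,M(q).
\]
\end{lemma}

\begin{proof}
Let \(A\) be the event in question. We decide it as follows, keeping a set of reached vertices which is initially \(S\). If the colour of some reached vertex has not been examined, examine it, and stop if it is green. Otherwise, reveal a new edge of \(H\) touching the reached set, and add its endpoints to the set if it is open. If there is no such edge, stop.

Let \(T\) be the number of revealed edges, and let \(Z\) be the sum of \(\omega_e-q\) over these edges. Given everything that was seen, \(A\) is determined and the other edges still have law \(\PP_q\). Hence
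\[
q(1-q)M'(q)=\sum_e\EE_q[(\omega_e-q)\mathds{1}_A]=\EE_q[Z\mathds{1}_A].
\]
By optional stopping, \(\EE_q[Z^2]=q(1-q)\EE_q[T]\). The Cauchy--Schwarz inequality therefore gives
\[
M'(q)^2\leq\frac{M(q)\,\EE_q[T]}{q(1-q)}.
\]
Every revealed edge touches a vertex which was examined and found not to be green. Whether \(v\) is examined is independent of its colour, and \(ae^{-ha}\leq(1-e^{-ha})/h\) for \(a\geq0\). Thus
\[
\EE_q[T]\leq\sum_v\deg(v)\,\PP(v\text{ is examined and not green})\leq\frac1h\sum_v\PP(v\text{ is examined and green})=\frac{M(q)}{h},
\]
where the last step uses that we stop at the first green vertex. It follows that \(M'\leq4M/\sqrt h\) on \([1/8,1/2]\). Since \(M\) is increasing, integrating gives the claim.
\end{proof}

Finally, we quote two results which are needed only for Corollary~\ref{corollary: noise}. For a general Boolean function, \(I_i\) denotes the probability that flipping the \(i\)th bit changes its value. For connection functions this agrees with our definition.

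\begin{theorem}\label{theorem: quoted}
Let \((f_n)\) be a sequence of Boolean functions, and let \((p_n)\) be bounded away from zero and one.
\begin{enumerate}[(i)]
\item {\rm(\cite{bks} for \(p_n=1/2\), and \cite[Theorem~7]{kk} in general.)} If \(\sum_iI_i^2\to0\), then \((f_n)\) is noise sensitive.
\item {\rm(\cite[Proposition~1.17]{js}.)} If \((f_n)\) is non-degenerate and noise sensitive, then it is volatile.
\end{enumerate}
\end{theorem}

\section{A bound for the probability of being fragile using the ghost field}\label{sec: fragile}

For an integer \(k\geq1\), we set
\begin{equation}\label{eq: scales}
r_k\coloneqq2^k\qquad\text{and}\qquad\eps_k\coloneqq\frac{1}{2000\sqrt{k\,r_k}}.
\end{equation}

\begin{definition}
A vertex \(x\) is \emph{\(k\)-weak} in \(\omega\) if
\[
\PP\bigl(\vol(\cC_x(\omega^{\eps_k}))<r_k\bigm|\omega\bigr)>1/4.
\]
It is \emph{\(k\)-fragile} in \(\omega\) if it is \(k\)-weak and \(\vol(\cC_x(\omega))\geq3r_k\).
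\end{definition}

Note that a \(k\)-weak vertex remains \(k\)-weak when edges are removed from \(\omega\). This section is devoted to the following estimate.

\begin{proposition}\label{proposition: fragile}
For every graph \(G\), vertex \(x\), integer \(k\geq1\) and \(q\in[1/4,1/2]\),
\[
\PP_q(x\text{ is \(k\)-fragile})\leq14\,r_k^{-5}.
\]
\end{proposition}

We first iterate Lemma~\ref{lemma: linear}, to show that open paths to the ghost field can usually avoid most edges of a sparse random set.

\begin{lemma}\label{lemma: chain}
Let \(\omega\) have law \(\PP_q\) with \(q\in[1/4,1/2]\). Independently, mark each edge with probability \(\eta\leq1/2\), and take a ghost field of intensity \(h\). Let \(D\) be the least number of marked edges on an open path from \(x\) to a green vertex, with \(D=\infty\) if there is no such path. Then for all integers \(j\geq0\),
\[
\PP(j\leq D<\infty)\leq\bigl(2\eta/\sqrt h\bigr)^j.
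\]
\end{lemma}

\begin{proof}
It suffices to show that
\begin{equation}\label{eq: one step}
\PP(j+1\leq D<\infty)\leq\frac{2\eta}{\sqrt h}\,\PP(j\leq D<\infty).
\end{equation}
For \(j\geq1\), let \(U\) be the set of vertices that can be reached from \(x\) by an open path with at most \(j-1\) marked edges. Let \(S\) be the set of vertices outside \(U\) which are joined to \(U\) by an open edge. For \(j=0\), let \(U=\emptyset\) and \(S=\{x\}\). In both cases, every vertex of \(S\) can be reached from \(x\) by an open path with at most \(j\) marked edges, and \(D\geq j\) exactly when \(U\) has no green vertex.

For any \(U_0\subseteq V\), the event \(\{U=U_0\}\) depends only on the states and marks of the edges touching \(U_0\). Condition on \(U\), on these states and marks, and on the colours in \(U\), and suppose that \(D\geq j\). Then \(S\) is determined. In the subgraph \(H\) induced by \(V\setminus U\), the states, marks and colours have their original law.

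Now \(D<\infty\) if and only if \(S\) is joined to a green vertex by an open path in \(H\). In the notation of Lemma~\ref{lemma: linear}, this has conditional probability \(M(q)\). If there is such a path without marked edges, then \(D=j\), and this has conditional probability \(M(q(1-\eta))\). Since \(q(1-\eta)\geq1/8\) and \(q\eta\leq\eta/2\), Lemma~\ref{lemma: linear} gives
\[
M(q)-M(q(1-\eta))\leq\frac{2\eta}{\sqrt h}\,M(q).
\]
Taking expectations proves~\eqref{eq: one step}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: fragile}]
Write \(r=r_k\) and \(\eps=\eps_k\), and set
\[
j\coloneqq4k,\qquad\eta\coloneqq16j\eps,\qquad h\coloneqq j/r.
\]
Then \(\eta\leq1/2\) and \(2\eta/\sqrt h=64\eps\sqrt{kr}=0.032<e^{-3}\).

Mark each edge with probability \(\eta\), and give each marked edge an independent uniform label in \(\{1,\dots,16j\}\). Let \(W_i\) be the cluster of \(x\) after the edges with label \(i\) have been removed from \(\omega\). Given \(\omega\), each \(W_i\) has the law of \(\cC_x(\omega^\eps)\).

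Fix an \(\omega\) in which \(x\) is \(k\)-fragile, and let \(X\) be the number of labels \(i\) with \(\vol(W_i)<r\). Then \(X\leq16j\) and \(\EE[X\mid\omega]>4j\), so \(\PP(X\geq2j\mid\omega)\geq1/7\).

Suppose that \(X\geq2j\), and choose a set \(J\) of \(2j\) such labels. Let \(U\) be the set of vertices that can be reached from \(x\) by an open path with at most \(j\) marked edges. Such a path carries at most \(j\) labels, so each vertex of \(U\) lies in \(W_i\) for at least \(j\) of the labels \(i\in J\). Consequently,
\[
j\vol(U)\leq\sum_{i\in J}\vol(W_i)<2jr.
\]
Thus \(\vol(U)<2r\), and hence \(\vol(\cC_x\setminus U)\geq r\).

Now add a ghost field of intensity \(h\). With conditional probability at least \(e^{-2hr}(1-e^{-hr})\geq e^{-2j}/2\), there is a green vertex in \(\cC_x\setminus U\) but none in \(U\). In that case \(j<D<\infty\). By Lemma~\ref{lemma: chain},
\[
\frac17\cdot\frac{e^{-2j}}{2}\,\PP_q(x\text{ is \(k\)-fragile})\leq\PP(j\leq D<\infty)\leq e^{-3j}.
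\]
Since \(e^{-j}=e^{-4k}\leq r^{-5}\), the proposition follows.
\end{proof}

\section{A bound for the number of edges between large clusters using a gap in the volumes}\label{sec: gap}

Let \(\cB_r=\cB_r(\omega)\) be the set of edges whose endpoints lie in two different clusters of \(\omega\), both of volume at least \(r\). The argument of~\cite{akn,h1} gives \(\EE_q|\cB_r|\lesssim|E|r^{-1/2}\). In this section we show that, at a suitable scale, this can be improved by more than the factor \(\sqrt k\) which was lost in~\eqref{eq: scales}.

\begin{proposition}\label{proposition: gap}
For every \(\delta>0\) there is an integer \(m\geq16\) with the following property. For every graph \(G\) there is an integer \(k\in[m,2m)\) such that
\[
\EE_{(1-\eps_k)/2}|\cB_{r_k}|\leq\delta\,\eps_k\,|E|.
\]
\end{proposition}

We may assume that \(E\neq\emptyset\) and that \(G\) has no isolated vertices. The proof has two steps. The first is the summation argument of~\cite{akn}, in the form given in~\cite{h1}. We include it because our graphs are not transitive. For a cluster \(\cC\), let \(Z(\cC)\) be the sum of \(q-\omega_e\) over the edges \(e\) touching \(\cC\).

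\begin{lemma}\label{lemma: akn}
For \(q\in[1/4,1/2]\) and \(r\geq1\),
\[
\EE_q|\cB_r|\lesssim\sum_{v\in V}\deg(v)\,\EE_q\biggl[\frac{|Z(\cC_v)|}{\max(r,\vol(\cC_v))}\biggr].
\]
\end{lemma}

\begin{proof}
Take a ghost field of intensity \(1/r\). Let \(n_e\in\{0,1,2\}\) be the number of clusters which are touched by \(e\) and contain a green vertex. The event \(\{n_e\geq1\}\) says that an endpoint of \(e\) is joined to a green vertex in \(\omega\setminus\{e\}\), so it is independent of \(\omega_e\). On the event \(\{n_e=2\}\) the edge \(e\) is closed. Writing \(n_e=\mathds{1}(n_e\geq1)+\mathds{1}(n_e=2)\), we obtain
\[
q\sum_e\PP(n_e=2)=\EE\sum_e(q-\omega_e)n_e=\EE_q\sum_{\cC}\bigl(1-e^{-\vol(\cC)/r}\bigr)Z(\cC),
\]
where the last sum is over all clusters. The left-hand side is at least \(q(1-e^{-1})^2\,\EE_q|\cB_r|\). On the right-hand side we use
\[
1-e^{-\vol(\cC)/r}\leq\frac{\vol(\cC)}{\max(r,\vol(\cC))}=\sum_{v\in\cC}\frac{\deg(v)}{\max(r,\vol(\cC))}.\qedhere
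\]
\end{proof}

In the second step, we express this bound through the distribution of volumes at the single parameter \(1/2\). For \(j\geq0\), let
\[
A_j(v)\coloneqq\bigl\{2^j\leq\vol(\cC_v)<2^{j+1}\bigr\}\qquad\text{and}\qquad\pi_j\coloneqq\sum_{v\in V}\frac{\deg(v)}{2|E|}\,\PP_{1/2}(A_j(v)).
\]
Note that \(\sum_j\pi_j=1\).

\begin{lemma}\label{lemma: dyadic}
For \(k\geq1\), \(\eps\in(0,1/2]\) and \(q=(1-\eps)/2\),
\[
\EE_q|\cB_{r_k}|\lesssim|E|\,r_k^{-1/2}\sum_{j\geq0}2^{-|j-k|/2}\min\bigl(1,\,e^{5\eps^22^j}\pi_j^{2/3}\bigr).
\]
\end{lemma}

\begin{proof}
Explore \(\cC_v\) by revealing, one at a time, the edges touching the part of the cluster found so far. This reveals exactly the edges touching \(\cC_v\), so it ends after at most \(\vol(\cC_v)\) steps. Hence \(A_j(v)\) is decided by the first \(T=2^{j+1}\) steps, and on this event \(|Z(\cC_v)|\leq Z^*\). By Lemma~\ref{lemma: exploration}(i) with \(u=6\), followed by Lemma~\ref{lemma: exploration}(iii) and the inequality \((5/6)^2\geq2/3\),
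\[
\EE_q\bigl[|Z(\cC_v)|\mathds{1}_{A_j(v)}\bigr]\lesssim2^{j/2}\,\PP_q(A_j(v))^{5/6}\leq2^{j/2}\min\bigl(1,\,e^{5\eps^22^j}\PP_{1/2}(A_j(v))^{2/3}\bigr).
\]
Insert this into Lemma~\ref{lemma: akn}, and average over \(v\) using Jensen's inequality. Since \(2^{j/2}/\max(2^k,2^j)=r_k^{-1/2}2^{-|j-k|/2}\), the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: gap}]
Let \(L\geq1\) and \(m\geq16\) be parameters, to be chosen below. Set \(\sigma_k\coloneqq\sum_j2^{-|j-k|/2}\pi_j\). As \(\sum_{i\in\mathbb{Z}}2^{-|i|/2}<6\), we have \(\sum_k\sigma_k\leq6\). Hence there is \(k\in[m,2m)\) with \(\sigma_k\leq6/m\). For this \(k\), H\"older's inequality gives
\begin{equation}\label{eq: gap}
\sum_{j\geq0}2^{-|j-k|/2}\pi_j^{2/3}\leq6^{1/3}\sigma_k^{2/3}\leq6m^{-2/3}.
\end{equation}
Apply Lemma~\ref{lemma: dyadic} with \(\eps=\eps_k\), and split the sum according to whether \(2^j>L\eps^{-2}\).

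If \(2^j>L\eps^{-2}\), then \(j>k\), and we bound the minimum by \(1\). These terms contribute at most a universal constant times
\[
|E|\sum_{j\colon2^j>L\eps^{-2}}2^{-j/2}\lesssim|E|\,\eps L^{-1/2}.
\]
For the other terms we have \(e^{5\eps^22^j}\leq e^{5L}\). We then use~\eqref{eq: gap}, together with \(r_k^{-1/2}=2000\sqrt k\,\eps\lesssim\sqrt m\,\eps\). Altogether,
\[
\EE_{(1-\eps)/2}|\cB_{r_k}|\lesssim\eps|E|\bigl(L^{-1/2}+e^{5L}m^{-1/6}\bigr).
\]
It remains to choose first \(L\) and then \(m\) large, depending only on \(\delta\).
\end{proof}

\section{Proof of the main result}\label{sec: main}

We now prove Theorem~\ref{theorem: main}, by way of two lemmas about the case \(p=1/2\), and then deduce the corollaries.

Call an edge \emph{separating} if its endpoints lie in two different clusters of \(\omega\), both of which contain a terminal. Equivalently, the edge is closed and pivotal, which has probability \((1-p)I_e(p)\). Let \(N(G,K)\) be the expected number of separating edges under \(\PP_{1/2}\).

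We will use the following observation twice. Suppose that we know the states of all edges outside a set \(F\). Form a network \((G',K')\) whose vertices are the clusters of \(\omega\setminus F\), whose edges are the edges of \(F\), and whose terminals are the clusters meeting \(K\). We call this the \emph{network induced on \(F\)}. It has at most \(|F|\) edges and at most \(|K|\) terminals. An edge of \(F\) is separating in \((G,K)\) if and only if it is separating in \((G',K')\).

\begin{lemma}\label{lemma: restriction}
Let \(\gamma\in(0,1)\), and suppose that \(N(G,K)\leq B|E|^\gamma|K|^{1-\gamma}\) for all networks with at most \(n_0\) edges. Let \((G,K)\) be such a network, let \(\eps\in(0,1/2]\), and set \(q=(1-\eps)/2\). Let \(\cS(\omega)\) and \(\cD(\omega)\) be sets of edges depending on \(\omega\). Assume that every \(e\in\cS(\omega)\) is separating and satisfies \(\PP(e\in\cD(\omega^\eps)\mid\omega)\geq1/2\). Then
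\[
\EE_{1/2}|\cS|\leq\frac{2B}{\eps}\bigl(2\eps\,\EE_q|\cD|\bigr)^\gamma|K|^{1-\gamma}.
\]
\end{lemma}

\begin{proof}
Let \(\omega\) have law \(\PP_{1/2}\). Let \(R\) contain each edge independently with probability \(\eps\), independently of \(\omega\), so that we may take \(\omega^\eps=\omega\setminus R\). Set
\[
F\coloneqq R\cap\cD(\omega\setminus R),
\]
and let \(Y\) be the number of separating edges of \(\omega\) which belong to \(F\).

If \(e\in\cS(\omega)\), then \(e\) is closed. Given \(\omega\), the set \(\omega\setminus R\) is therefore independent of the event \(\{e\in R\}\). It follows that \(\PP(e\in F\mid\omega)\geq\eps/2\), and so
\begin{equation}\label{eq: lower}
\EE[Y]\geq\frac\eps2\,\EE_{1/2}|\cS|.
\end{equation}

For an upper bound, note that \(F\) is determined by \(R\) and \(\omega\setminus R\). Given these and the states of the edges in \(R\setminus F\), the edges of \(F\) are still independently open with probability \(1/2\). Applying the hypothesis to the network induced on \(F\), and then Jensen's inequality, we get
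\begin{equation}\label{eq: upper}
\EE[Y]\leq B\,\EE\bigl[|F|^\gamma\bigr]|K|^{1-\gamma}\leq B\,(\EE|F|)^\gamma|K|^{1-\gamma}.
\end{equation}

Finally, given that \(e\in R\), the set \(\omega\setminus R\) has law \(\PP_q\) conditioned on \(e\) being closed. As \(1-q\geq1/2\), this gives \(\PP(e\in F)\leq2\eps\,\PP_q(e\in\cD)\), and hence \(\EE|F|\leq2\eps\,\EE_q|\cD|\). Combining this with~\eqref{eq: lower} and~\eqref{eq: upper} completes the proof.
\end{proof}

\begin{lemma}\label{lemma: half}
There are universal constants \(c\in(0,1/4]\) and \(B_0<\infty\) such that every network satisfies
\[
N(G,K)\leq B_0\,|E|^{1/2-c}|K|^{1/2+c}.
\]
\end{lemma}

\begin{proof}
Let \(m\) be given by Proposition~\ref{proposition: gap} for \(\delta=2^{-17}\). Choose \(c\in(0,1/4]\) so small that \(\eps_{2m}^{-2c}\leq2\), and set \(\gamma\coloneqq1/2-c\in[1/4,1/2)\).

Fix \(n_0\), and let \(B\) be the least constant such that \(N(G,K)\leq B|E|^\gamma|K|^{1-\gamma}\) for all networks with at most \(n_0\) edges. Since \(N(G,K)\leq|E|\), and \(N(G,\emptyset)=0\), we know that \(B\) is finite. We will show that every such network satisfies
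\begin{equation}\label{eq: bootstrap}
N(G,K)\leq\bigl(3\cdot4^m+B/2\bigr)|E|^\gamma|K|^{1-\gamma}.
\end{equation}
This implies \(B\leq6\cdot4^m\) for every \(n_0\), which proves the lemma.

If \(|E|\leq|K|\), then~\eqref{eq: bootstrap} follows from \(N(G,K)\leq|E|\). Assume therefore that \(|E|>|K|\). Let \(k\in[m,2m)\) be the scale which Proposition~\ref{proposition: gap} provides for \(G\), and write \(r=r_k\) and \(\eps=\eps_k\). Consider the following three sets of separating edges:
\begin{itemize}
\item \(\cS_0\), those which touch a cluster of volume less than \(3r\);
\item \(\cS_1\), those with no \(k\)-weak endpoint;
\item \(\cS_2\), those with a \(k\)-fragile endpoint.
\end{itemize}
A \(k\)-weak endpoint of a separating edge outside \(\cS_0\) is \(k\)-fragile. Hence every separating edge belongs to at least one of the three sets.

\emph{The set \(\cS_0\).} Each cluster touched by a separating edge contains a terminal, and there are at most \(|K|\) such clusters. Thus
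\[
|\cS_0|\leq3r|K|\leq3\cdot4^m|E|^\gamma|K|^{1-\gamma}.
\]

\emph{The set \(\cS_1\).} Let \(e\in\cS_1(\omega)\). The endpoints of \(e\) lie in different clusters of \(\omega^\eps\). Each of these clusters has volume less than \(r\) with conditional probability at most \(1/4\). So Lemma~\ref{lemma: restriction} applies with \(\cD=\cB_r\). Together with Proposition~\ref{proposition: gap}, it gives
\[
\EE_{1/2}|\cS_1|\leq\frac{2B}{\eps}\bigl(2\delta\eps^2|E|\bigr)^\gamma|K|^{1-\gamma}=2(2\delta)^\gamma\eps^{-2c}B\,|E|^\gamma|K|^{1-\gamma}\leq\frac B4|E|^\gamma|K|^{1-\gamma}.
\]
Here we used \((2\delta)^\gamma\leq2^{-4}\) and \(\eps^{-2c}\leq\eps_{2m}^{-2c}\leq2\).

\emph{The set \(\cS_2\).} Let \(\eps'\coloneqq1/(6r)\), and let \(\cD(\omega)\) be the set of all edges with an endpoint which is \(k\)-fragile in \(\omega\). Suppose that \(x\) is \(k\)-fragile in \(\omega\). By growing \(\cC_x\) one vertex at a time, we find an open tree containing \(x\) which has at most \(3r\) edges and whose vertex set has volume at least \(3r\). This tree is contained in \(\omega^{\eps'}\) with conditional probability at least \(1-3r\eps'=1/2\). Since thinning preserves \(k\)-weakness, \(x\) is then \(k\)-fragile in \(\omega^{\eps'}\).

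So Lemma~\ref{lemma: restriction} applies with \(\eps'\) in place of \(\eps\). By Proposition~\ref{proposition: fragile}, we have \(\EE_{(1-\eps')/2}|\cD|\leq28r^{-5}|E|\). Hence
\[
\EE_{1/2}|\cS_2|\leq12rB\Bigl(\frac{28}{3}\,r^{-6}|E|\Bigr)^\gamma|K|^{1-\gamma}\leq48r^{-1/2}B\,|E|^\gamma|K|^{1-\gamma}\leq\frac B4|E|^\gamma|K|^{1-\gamma},
\]
where we used \(1/4\leq\gamma\leq1/2\) and \(r\geq2^{16}\).

Adding the three estimates gives~\eqref{eq: bootstrap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
By conditioning on the edges outside \(F\) and passing to the network induced on \(F\), we may assume that \(F=E\).

Let \(\lambda\coloneqq-\log(1-p)\). Replace each edge by a Poisson number of parallel copies with mean \(2\lambda\), independently for different edges, and open each copy with probability \(1/2\). For each original edge, the numbers of open and closed copies are independent Poisson variables with mean \(\lambda\). Declaring an original edge open when it has an open copy therefore produces the law \(\PP_p\), with the same clusters.

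The separating copies are exactly the closed copies of separating original edges, and the numbers of closed copies are independent of the clusters. So the expected number of separating copies is \(\lambda(1-p)\sum_eI_e(p)\). By Lemma~\ref{lemma: half} and Jensen's inequality,
\[
\lambda(1-p)\sum_{e\in E}I_e(p)\leq B_0\,(2\lambda|E|)^{1/2-c}|K|^{1/2+c}.
\]
As \(\lambda\geq p\), we have \(\lambda^{-1/2-c}\leq1/p\), and the theorem holds with \(C=2B_0\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: noise}]
Fix \(n\), and list the influences of \(f_n\) as \(a_1\geq a_2\geq\cdots\). We may assume that \(a_1>0\). Apply Theorem~\ref{theorem: main} to the set of the \(j\) most influential edges. This gives \(a_j\leq C'j^{-1/2-c}\), where \(C'\) depends only on \(\inf_np_n(1-p_n)\). With \(J\coloneqq\lceil1/a_1\rceil\), we get
\[
\sum_ja_j^2\leq Ja_1^2+(C')^2\sum_{j>J}j^{-1-2c}\leq2a_1+\frac{(C')^2}{2c}\,a_1^{2c}.
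\]
If \(a_1\to0\), then Theorem~\ref{theorem: quoted} shows that \((f_n)\) is noise sensitive, and that it is volatile if it is non-degenerate.

Conversely, since \(f_n\) is increasing, its Fourier--Walsh coefficient at a single edge \(e\) equals \(\sqrt{p_n(1-p_n)}\,I_e(p_n)\). Therefore
\[
\Cov\bigl(f_n(\omega_0),f_n(\omega_t)\bigr)=\sum_{S\neq\emptyset}e^{-t|S|}\hat f_n(S)^2\geq e^{-t}p_n(1-p_n)\,a_1^2,
\]
so noise sensitivity forces \(a_1\to0\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: amenable}]
Let \((V_i)\) be a F{\o}lner sequence, and let \(G_i\) be the subgraph induced by \(V_i\). Let \(V_i^r\) be the set of vertices at distance more than \(r\) from the complement of \(V_i\). Then \(|V_i^r|/|V_i|\to1\) for each \(r\).

(i) Let \(a\) be the sum of the probabilities in question over the edges at a given vertex. By transitivity, \(a\) does not depend on the vertex. If \(e\) touches \(V_i^r\) and the event occurs in \(G\), then it also occurs in \(G_i\).

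Let \(K\) contain each vertex of \(V_i\) independently with probability \(1/r\). Two disjoint sets with at least \(r\) vertices each both meet \(K\) with probability at least \(1/4\). Applying Theorem~\ref{theorem: main} to \((G_i,K)\), and averaging over \(K\) with Jensen's inequality, we obtain
\[
\frac14\cdot\frac{|V_i^r|\,a}{2}\leq\frac{C}{p(1-p)}\,(\Delta|V_i|)^{1/2-c}\Bigl(\frac{|V_i|}{r}\Bigr)^{1/2+c}.
\]
Dividing by \(|V_i|\) and letting \(i\to\infty\) proves (i).

(ii) Let \(\tau_e(p)\) be the probability that the endpoints of \(e\) lie in different clusters of \(\omega\setminus\{e\}\). Let \(\kappa_i(p)\) be the expected number of clusters in \(G_i\), divided by \(|V_i|\). The number of clusters is the sum over the vertices of the reciprocal of their cluster sizes. For a vertex of \(V_i^r\), this reciprocal differs by at most \(1/r\) between \(G_i\) and \(G\). Hence \(\kappa_i\to\kappa\).

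By the Margulis--Russo formula, \(-|V_i|\kappa_i'(p)\) is the sum over the edges \(e\) of \(G_i\) of the analogue of \(\tau_e(p)\) in \(G_i\). If \(e\) has an endpoint \(x\in V_i^r\), this analogue lies between \(\tau_e(p)\) and its analogue in the ball of radius \(r\) around \(x\). The latter decreases to \(\tau_e(p)\) as \(r\to\infty\). By transitivity and bounded convergence,
\[
\kappa(p)=1-\frac12\int_0^p\sum_{e\ni o}\tau_e(t)\,dt.
\]
It therefore suffices to show that each \(\tau_e\) has a locally \(c\)-H\"older derivative.

Let \(g_j(p)\) be the probability that the endpoints of \(e\) lie in different clusters of \(\omega\setminus\{e\}\), and that the smaller of the two has between \(2^j\) and \(2^{j+1}-1\) vertices. By (i), the two clusters are almost surely not both distinct and infinite, so \(\tau_e=\sum_{j\geq0}g_j\).

Fix a compact interval in \((0,1)\), and let the implicit constants below depend on it and on \(\Delta\). By (i), \(g_j=O(2^{-(1/2+c)j})\). The event defining \(g_j\) is decided by exploring each of the two clusters until it is complete or has \(2^{j+1}\) vertices, which reveals at most \(\Delta2^{j+2}\) edges. Choose \(u\) so large that \((1/2+c)(1-1/u)\geq(1+c)/2\). Then Lemma~\ref{lemma: exploration}(ii) gives
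\[
|g_j'|=O\bigl(2^{-cj/2}\bigr)\qquad\text{and}\qquad|g_j''|=O\bigl(2^{(1-c)j/2}\bigr).
\]
Thus \(\sum_jg_j'\) converges uniformly to \(\tau_e'\), and
\[
|\tau_e'(p)-\tau_e'(p')|=O\Bigl(\sum_{j\geq0}\min\bigl(2^{-cj/2},\,2^{(1-c)j/2}|p-p'|\bigr)\Bigr)=O\bigl(|p-p'|^c\bigr).\qedhere
\]
\end{proof}

\begin{remark}
The constant \(c\) produced by the proof is extremely small, and we do not determine the optimal exponent in Theorem~\ref{theorem: main}. The proof also uses that the edges are undirected, since Lemma~\ref{lemma: akn} rests on the partition of the vertices into clusters. We do not know whether Question~\ref{question} has the same answer for directed networks.
\end{remark}

\end{document}
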